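\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Bialgebraic families of differential equations]{Bialgebraic families of linear differential equations with regular singularities}
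\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient algebraic condition, in any rank and on any compact Riemann surface, for an algebraic family of regular singular systems with fixed singular points to correspond to an algebraic family of monodromy representations. When the exponents are fixed, the condition is that the characteristic polynomial of the $p$-curvature depends on exactly half as many parameters as the monodromy does. We also bound from below the transcendence degree of the parameterized monodromy of every family, and deduce that the monodromy representations of $\mathrm{SL}_n$-opers are Zariski dense in the character variety.
\end{abstract}
\maketitle

\section{Introduction}
Let
\begin{equation}\label{fuchs}
\frac{\partial Y}{\partial x}=\sum_i\frac{A_i(t)}{x-a_i}\,Y
\end{equation}
be a Fuchsian system of size $n$ whose residues are regular functions on an irreducible complex algebraic variety $T$, and let $F=\C(T)$. Continuation of solutions along a loop $\gamma$ gives a monodromy matrix $M_\gamma(t)$. The traces $\chi_\gamma(t)=\tr M_\gamma(t)$ are analytic on $T$. They determine the monodromy representation up to semisimplification, that is, as a point of the character variety. For $n=1$ the passage from residues to monodromy is the exponential map, whose functional transcendence is described by Ax's theorem \cite{Ax}. In particular, an irreducible algebraic variety has an algebraic image only if it is a translate of a rational linear subspace.

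For general $n$, Mitschi and Singer \cite{MS} proved that the $M_\gamma(t)$ generate a Kolchin-dense subgroup of the parameterized Picard-Vessiot group of \cite{CS}, once their entries have been adjoined to the field of coefficients. They also proved that an analytic family of representations is locally the monodromy of an analytic family of regular singular systems. Dreyfus \cite{Dr} extended the density theorem to irregular singularities. Both results of \cite{MS} take us out of the algebraic category, and so they raise two questions. How transcendental is the monodromy over $F$? And when can the family of equations and the family of representations both be algebraic?

The second question goes back to Simpson \cite{Si90,Si93}, who answered it in rank one on projective varieties: the subvarieties which are algebraic in both the de Rham and the Betti moduli space are finite unions of translates of tori that come from abelian varieties. Budur and Wang \cite{BW} developed the theory for open varieties, the rigid case is studied in \cite{BLW}, and such subvarieties play a role in work on the Shafarevich conjecture \cite{BBT}. In rank two, Dumas and Kent \cite{DK} showed that the projective structures on a compact Riemann surface have Zariski dense holonomy in the character variety. To our knowledge no general criterion was known in any rank greater than one.

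In this paper we give such a criterion for all ranks, and for systems on any compact Riemann surface. We attach the following numbers to a family:
\begin{itemize}
\item $\mu$, the number of moduli, is the generic rank of the map $t\mapsto(\chi_\gamma(t))_\gamma$;
\item $\tau$ and $\tau_F$ are the transcendence degrees of the $\chi_\gamma$ over $\C$ and over $F$;
\item $e$ is the number of algebraically independent exponents;
\item $\nu$ is the number of parameters on which the characteristic polynomial of the $p$-curvature depends, for almost all reductions modulo $p$.
\end{itemize}
The number $\nu$ can also be read off in characteristic zero from an equivalent scalar equation. We call the family \emph{bialgebraic} if $\tau=\mu$, that is, if its monodromy fills a nonempty open part of its own Zariski closure. Our main result, Theorem \ref{main}, states that
\begin{equation}\label{ineq}
\mu\ \le\ 2\nu-e\ \le\ \tau_F\ \le\ \tau,
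\end{equation}
and that \emph{the family is bialgebraic if and only if $\mu=2\nu-e$ and it has $e$ independent contiguity relations}. If the exponents are fixed, or if there are no singular points as in Simpson's setting, the criterion is simply $\mu=2\nu$. It follows that bialgebraic families with fixed exponents have an even number of moduli, and that bialgebraicity is preserved by all automorphisms of the field $\C$.

In Section 2 we compactify the parameter space, attach a spectral curve to each boundary point and identify $\nu$. In Section 3 we show that the periods of these curves can be recovered from the growth of the monodromy, which gives the lower bound for $\tau_F$. In Section 4 we prove a volume estimate, which gives the upper bound for $\mu$ and controls the case of equality. Section 5 contains the criterion and its applications.

\section{Parameterized systems and their spectral curves}

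Let $X$ be a smooth connected projective curve over $\C$ and $S\subset X$ a set of $s\ge0$ points. Let $T$ be a smooth irreducible variety of dimension $m$ with function field $F$.

\begin{definition}
A \emph{family} is an algebraic vector bundle $E$ of rank $n$ on $X\times T$ with an $\cO_T$-linear connection $\nabla:E\to E\otimes\Omega^1_X(S)$. Its \emph{exponents} are the eigenvalues of the residues of $-\nabla$.
\end{definition}

Replacing $T$ by a dense open subset of a finite cover changes none of the numbers in \eqref{ineq}. We therefore assume that the exponents are the components of a morphism $\eps:T\to\C^{ns}$. Thus $e=\dim\eps(T)$.

We write $t\sim t'$ if the differential modules over $\C(X)$ with parameters $t$ and $t'$ have isomorphic semisimplifications. By the Riemann-Hilbert correspondence \cite{De}, this holds if and only if $\chi_\gamma(t)=\chi_\gamma(t')$ for all $\gamma\in\pi_1(X\setminus S)$.

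\begin{definition}
A vector $k\in\Z^{ns}$ is a \emph{contiguity} if for every $t$ in a dense Zariski open subset of $T$ there is a $t'\in T$ with $t'\sim t$ and $\eps(t')=\eps(t)+k$.
\end{definition}

\subsection{A boundary for the parameter space}
Fix a nonconstant $x\in\C(X)$ and let $\partial_x=d/dx$. By the cyclic vector lemma \cite[Chapter 2]{PS}, $E$ has a rational frame in which the horizontal sections are the columns $(y,\partial_xy,\dots,\partial_x^{n-1}y)$ with
\begin{equation}\label{scalar}
\partial_x^ny+c_1\partial_x^{n-1}y+\dots+c_ny=0,\qquad c_j\in\C(X\times T).
\end{equation}
This equation will in general have apparent singularities that move with $t$.

\begin{lemma}\label{model}
There are a smooth projective variety $P$, whose function field is finite over $F$, and an effective divisor $D$ on $P$ with the following properties. The map $\eps$ extends to a morphism $P\to\PP^{ns}$. The variety $P$ is covered by affine open sets $O$ on which $D$ has an equation $\lambda$ and
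\[
\lambda^jc_j=w_j/w_0,\qquad w_0,\dots,w_n\in\cO(O)\otimes\C(X),
\]
where $w_0(\cdot,t)\neq0$ for all $t\in O$, and $(w_1,\dots,w_n)(\cdot,t)\ne0$ for all $t\in O\cap D$.
\end{lemma}

\begin{proof}
Write $c_j=\sum_kb_{jk}f_k\big/\sum_kb_{0k}f_k$, where $b_{jk}\in F$ and the $f_k\in\C(X)$ are linearly independent over $\C$. Let $\mathcal G$ consist of the nonzero ratios $b_{0k}/b_{0l}$ and of one $j$th root of each nonzero ratio $b_{jk}/b_{0l}$, $j\ge1$. By resolution of singularities there is a smooth projective $P$ with function field $F(\mathcal G)$ on which $\eps$, and the quotient of any two elements of $\mathcal G$, are morphisms to projective spaces.

Near a given point of $P$, of any two elements of $\mathcal G$ one divides the other. So some $b_{0l}$ divides all the $b_{0k}$, and we normalize it to be $1$. Among $1$ and the roots $b_{jk}^{1/j}$ there is one, say $\lambda^{-1}$, which divides all the others. Then $\lambda$ and the $\lambda^jb_{jk}$ are regular, and either $\lambda=1$ or some $\lambda^jb_{jk}$ with $j\ge1$ equals $1$. The order of $\lambda$ along a prime divisor $Z$ is
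\[
\max\Bigl(0,\ \max_j\,-\tfrac1j\operatorname{ord}_{X\times Z}c_j\Bigr),
\]
so the divisors of these local functions $\lambda$ glue.
\end{proof}

We call $(P,D)$ a \emph{model} of the family. Put $U=P\setminus D$. Choose a smooth Hermitian metric on $\cO(D)$ for which the canonical section has norm at most $1$, and let $R:U\to[1,\infty)$ be the inverse of this norm. Locally $R$ is comparable to $1/|\lambda|$.

Over $O$, the column $Y=(y,\lambda\partial_xy,\dots,\lambda^{n-1}\partial_x^{n-1}y)$ satisfies
\begin{equation}\label{comp}
\lambda\,\partial_xY=BY,
\end{equation}
where $B$ is the companion matrix of $z^n+\lambda c_1z^{n-1}+\dots+\lambda^nc_n$. We say that $x_0\in X\setminus S$ is \emph{ordinary for} $t_0\in O$ if $dx$ has no zero or pole at $x_0$, the $w_j$ are regular at $(x_0,t_0)$, and $w_0(x_0,t_0)\neq0$. For a given $t_0$ all but finitely many points are ordinary.

\begin{lemma}\label{upper}
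Each $\chi_\gamma$ extends holomorphically to $U$, and $\log|\chi_\gamma|\le C_\gamma R$ for some constant $C_\gamma$.
\end{lemma}

\begin{proof}
Given $t_0\in P$, represent the free homotopy class of $\gamma$ by a loop of points ordinary for $t_0$. For $t\in U$ near $t_0$, the monodromy of \eqref{comp} along this loop is holomorphic in $t$, and by Gronwall's inequality its norm is at most $\exp(C/|\lambda|)$. For general $t$ the system \eqref{comp} is rationally equivalent to the given one, so its trace is $\chi_\gamma(t)$. The lemma follows since $P$ is compact.
\end{proof}

Consider the vector spaces
\[
\cH=\bigoplus_{j=1}^nH^0\bigl(X,(\Omega_X^1)^{\otimes j}(jS)\bigr)\ \supset\ 
\cH_0=\bigoplus_{j=1}^nH^0\bigl(X,(\Omega_X^1)^{\otimes j}((j-1)S)\bigr).
\]
We let $\zeta\in\C^*$ act on the $j$th summand $\cH^j$ of $\cH$ by $\zeta^j$. The next lemma says that the apparent singularities disappear from \eqref{comp} along $D$. Here $D$ is a scheme, not necessarily reduced.

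\begin{lemma}\label{spectral}
\leavevmode
\begin{enumerate}
\item The classes of $\lambda^jc_j\,dx^j$ modulo $\lambda$ define elements $q_j$ of the space $\cH^j\otimes H^0(D,\cO_D(jD))$, and $q_1,\dots,q_n$ have no common zero on $D$.
\item The function $\lambda\eps$ is regular on $O$. If it vanishes at $t\in O\cap D$, then $q(t)=(q_1(t),\dots,q_n(t))$ lies in $\cH_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cV$ be the local ring of a prime divisor of $O$. On the regular two-dimensional scheme $X_\cV$, take the bundle $E$ on the generic fibre, and take the module spanned by the frame of \eqref{comp} at the generic point of the closed fibre. These define a vector bundle outside finitely many closed points. It extends to a reflexive, hence locally free, sheaf $E_\cV$. The operator $\lambda\nabla$ maps $E_\cV$ to $E_\cV\otimes\Omega^1_X(S)$, because it does so in codimension one. Its residues have eigenvalues $-\lambda\eps_i$, which therefore lie in $\cV$. Since $O$ is normal, $\lambda\eps$ is regular.

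Modulo $\lambda$ the operator $-\lambda\nabla$ is linear, and generically its matrix is $B\,dx$. So the coefficients of its characteristic polynomial are elements $q_j^\cV\in\cH^j\otimes\cV/\lambda$ with $w_0q_j^\cV\equiv w_j\,dx^j$. The coefficient of the pole of order $j$ of $q^\cV_j$ at a point of $S$ is the $j$th elementary symmetric function of the $-\lambda\eps_i$ belonging to that point.

Now let $t_0\in O\cap D$. Choose points $x_1,\dots,x_l$, ordinary for $t_0$, such that evaluation at these points is an isomorphism $\cH^j\to\C^l$. Let $\tilde q_j\in\cH^j\otimes\cO_{P,t_0}$ take the same values at the $x_i$ as $\lambda^jc_j\,dx^j$. Then $\tilde q_j$ reduces to $q_j^\cV$ for each prime divisor through $t_0$. Divisibility by $\lambda$ can be tested in these rings $\cV$. Hence the congruence $w_0\tilde q_j\equiv w_j\,dx^j$ and the description of the polar coefficients hold modulo $\lambda\cO_{P,t_0}$. The congruence determines $\tilde q_j$ modulo $\lambda$, so these classes glue. They have no common zero by Lemma \ref{model}.
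\end{proof}

The \emph{spectral cone} of the family is the closed algebraic subset
\[
\Sigma=\{0\}\cup\{\zeta\cdot q(t)\ |\ t\in D,\ \zeta\in\C^*\}\subset\cH .
\]
This construction is an elementary substitute for Simpson's compactification of the de Rham moduli space by Higgs bundles \cite{Si97}.

\subsection{The $p$-curvature}
All our data are defined over a finitely generated subring of $\C$. A \emph{reduction} is the base change along a homomorphism from this ring to $\overline{\mathbb F}_p$. A statement holds for \emph{almost all} reductions if it holds for all of them after one nonzero element of the ring has been inverted. The $p$-curvature of a reduction is the linear operator $\psi=(\nabla_{\partial_x})^p$. The coefficients of its characteristic polynomial can be written $\psi_j=\sum_k\psi_{jk}(t)g_k(x)$, with the $g_k$ linearly independent over $\overline{\mathbb F}_p$.

\begin{prop}\label{nu}
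Let $H$ be an ample divisor on $P$. The following numbers are equal, and we denote them by $\nu$:
\begin{enumerate}
\item the dimension of $\Sigma$;
\item the largest $j$ with $D^j\cdot H^{m-j}\ne0$;
\item the transcendence degree of the $\psi_{jk}$ over $\overline{\mathbb F}_p$, for almost all reductions.
\end{enumerate}
For the subfamily over a component of a general fibre of $\eps$, the corresponding number is $\nu-e$.
\end{prop}

\begin{proof}
If $D=0$ the first two numbers vanish. Otherwise the $(n!/j)$th powers of the coordinates of the $q_j$ generate $\cO_D(n!D)$, and they map $D$ onto a projective set of dimension $\dim\Sigma-1$. So for $j\ge1$ the number $D^j\cdot H^{m-j}=(D|_D)^{j-1}\cdot(H|_D)^{m-j}$ is positive if $j\le\dim\Sigma$ and zero otherwise.

Almost all reductions preserve the properties of the model, the regularity of $\lambda\eps$, the number $e$ and the intersection numbers. In the frame of \eqref{comp} we have
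\[
\lambda^p\psi=(\lambda\partial_x-B)^p\equiv(-B)^p\pmod\lambda
\]
(compare \cite{LP}). Thus $\lambda^{pj}\psi_j$ is regular at $(x_0,t_0)$ whenever $x_0$ is ordinary for $t_0$. Evaluating at several such $x_0$, we see that the $\lambda^{pj}\psi_{jk}$ are regular at $t_0$. If $t_0\in D$ they do not all vanish, since $B(\cdot,t_0)$ is not nilpotent. Therefore $1$ and the $\psi_{jk}^{n!/j}$ generate $\cO(n!pD)$. They define a morphism $\Psi$ from the reduction of $P$ to a projective space, and the dimension of its image is equal to both the second and the third number.

The fibres of $\Psi$ that meet $U$ are complete and contained in $U$. So $\eps$ is locally constant on them, and $(\Psi,\eps)$ also has an image of dimension $\nu$. Hence $\Psi$ maps a general fibre of $\eps$ onto a set of dimension $\nu-e$. With $L=\eps^*\cO(1)$, this says that $D^j\cdot L^e\cdot H^{m-e-j}\neq0$ exactly for $j\le\nu-e$. The same then holds in characteristic zero. There the components $P'$ of a general fibre are smooth and numerically equivalent to each other, and $(P',D|_{P'})$ is a model of the subfamily. This proves the last assertion.
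\end{proof}

\begin{example}\label{noapp}
Suppose that the poles of \eqref{scalar} do not move, so that $c_j=\sum_kb_{jk}(t)f_k(x)$. Then $1$ and the $b_{jk}^{n!/j}$ generate $\cO(n!D)$, so $\nu$ is the transcendence degree of the $b_{jk}$. The hypergeometric equation has $\mu=e=\nu=3$. Heun's equation with fixed exponents and variable accessory parameter has $e=0$ and $\nu=1$.
\end{example}

\section{Parameterized monodromy and periods}

We study the monodromy near $D$ by means of a valuation, following the method of Morgan and Shalen \cite{MoSh}. The family of norms constructed below is a version of the map to a building that Katzarkov, Noll, Pandit and Simpson \cite{KNPS} attach to a WKB problem. The idea of bounding the dimension of a Zariski closure by its limits at infinity appears, in rank two, in \cite{DK,Du}. Our arguments need no theory of buildings.

\subsection{Limits of the equation}
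A sequence $(t_k,\hbar_k)$ in $U\times\R_{>0}$ \emph{tends to} $q\in\Sigma\setminus\{0\}$ if
\[
t_k\to t_0\in D,\qquad \hbar_k/\lambda(t_k)\to\zeta\in\C^*,\qquad q=\zeta\cdot q(t_0).
\]
In this case $\hbar_k^jc_j(x,t_k)\,dx^j\to q_j$ locally uniformly on the points ordinary for $t_0$. We fix such a sequence and assume that $q\in\cH_0$.

The \emph{roots} of $q$ are the $n$ local $1$-forms $\alpha_1,\dots,\alpha_n$ that satisfy
\[
\alpha^n+q_1\alpha^{n-1}+\dots+q_n=0,
\]
counted with multiplicity. As $q\in\cH_0$, in a coordinate $z$ centered at any point of $X$ we have
\begin{equation}\label{rootbound}
|\alpha_i|\le C|z|^{-1+1/n}|dz| .
\end{equation}
Let $X'\subset X$ be the cofinite set of points that are ordinary for $t_0$ and at which distinct roots have distinct values. The distinct roots form a covering of $X'$. Its compactification $X_q$ is a compact Riemann surface, possibly disconnected. By \eqref{rootbound} the tautological form $\alpha$ is holomorphic on $X_q$. The \emph{real periods} of $q$ are the numbers $\re\int_c\alpha$ for $c\in H_1(X_q,\Z)$.

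Fix a nonprincipal ultrafilter $\omega$ on the indices $k$. For a complex sequence $z=(z_k)$ put $|z|=\lim_\omega|z_k|^{\hbar_k}$. The sequences with $|z|<\infty$, modulo those with $|z|=0$, form Robinson's field $\K$. It is an algebraically closed ultrametric field. It is also spherically complete, meaning that any nested sequence of balls has a common point (this is a diagonal argument, see \cite{Lu}).

By a \emph{norm} we shall mean the logarithm of an ultrametric norm. Over a spherically complete field, every norm on a finite-dimensional space $V$ has the form
\begin{equation}\label{split}
N(v)=\max_i\bigl(\ell_i+\log|\phi_i(v)|\bigr),
\end{equation}
where $\ell_i\in\R$ and $(\phi_i)$ is a basis of $V^*$ \cite[\S2.4.4]{BGR}. If $N'$ is given by $(\ell_i',\phi'_i)$ and $\phi_i'=\sum_jg_{ij}\phi_j$, then
\begin{equation}\label{compare}
\sup(N'-N)=\max_{i,j}\bigl(\ell_i'-\ell_j+\log|g_{ij}|\bigr).
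\end{equation}
For a set of indices $I$ write $\ell_I=\sum_{i\in I}\ell_i$ and $\phi_I=\bigwedge_{i\in I}\phi_i$. It follows from \eqref{compare} that the norm on $\bigwedge^rV$ given by the $(\ell_I,\phi_I)$ depends only on $N$. So does the norm that \eqref{split} defines after an extension of scalars.

\subsection{Families of norms}
Let $\tilde X$ be the universal cover of $X'$ and $\Gamma$ its group. A harmonic function on an open subset of $\tilde X$ is \emph{admissible} if its differential is zero or the real part of a root.

Let $V$ be a representation of $\Gamma$, of dimension at most $n$, over a subfield of $\K$. A family of norms $(N_x)_{x\in\tilde X}$ on $V$ is \emph{equivariant} if $N_{\gamma x}(\gamma v)=N_x(v)$. It is \emph{flat} if moreover it is locally given by \eqref{split} with a fixed basis $(\phi_i)$ and admissible functions $\ell_i(x)$. We call such an expression a \emph{chart}, and the forms $d\ell_i$ its \emph{slopes}.

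\begin{lemma}\label{wkb}
There is a representation $\rho$ of $\Gamma$ on $\K^n$ whose traces are the classes of the sequences $(\chi_\gamma(t_k))_k$, and which carries a flat family with slopes $\re\alpha_1,\dots,\re\alpha_n$.
\end{lemma}

\begin{proof}
Write the system with parameter $t_k$ as $\hbar_k\partial_xY=B_kY$, where $B_k$ is the companion matrix with coefficients $\hbar_k^jc_j(x,t_k)$. The $B_k$ converge locally uniformly on $X'$ to the companion matrix $B_\infty$ of $q$. The fundamental solutions normalized at a base point are defined on any compact subset of $\tilde X$ for large $k$. By Gronwall's inequality they define matrices $Y(x)\in\mathrm{GL}_n(\K)$, and $Y(\gamma x)=Y(x)\rho(\gamma)^{-1}$ for a representation $\rho$ with the stated traces. The family $N_x(v)=\max_i\log|(Y(x)v)_i|$ is equivariant.

To find charts we use the classical block diagonalization (see \cite[\S\S26--27]{Wa}). Near a point $x_0$ write $\alpha_i=\xi_i\,dx$ and $A=\diag(\xi_i)$. A confluent Vandermonde matrix, holomorphic and invertible near $x_0$, conjugates $B_\infty$ to its Jordan form. Apply this gauge transformation and then $\diag(1,\delta_k,\dots,\delta_k^{n-1})$, where $\delta_k=(\hbar_k+\sup\|B_k-B_\infty\|)^{1/n}$. The system becomes
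\[
\hbar_k\partial_xZ=(A+Q_k)Z,\qquad\|Q_k\|=O(\delta_k).
\]
Note that $\delta_k\to0$ and $\hbar_k\log\delta_k\to0$.

Choose a direction on which $\re(\alpha_i-\alpha_j)$ is nonzero at $x_0$ whenever $\alpha_i\ne\alpha_j$. Take a small, thin rhombus centered at $x_0$ with its long diagonal in this direction. For $\xi_i\neq\xi_j$, variation of constants along segments from the appropriate end of that diagonal gives a right inverse of $\hbar_k\partial_x-(\xi_i-\xi_j)$ on the bounded holomorphic functions. Its kernel is at most $\hbar_k^{-1}\exp(-c|x-x'|/\hbar_k)$ with $c>0$, so its norm is bounded independently of $k$.

Group the indices into blocks according to the function $\xi_i$. We look for a matrix $G$ with zero diagonal blocks such that
\[
\hbar_k\partial_xG-[A,G]=Q_k(I+G)-(I+G)\Delta,
\]
where $\Delta$ is the block diagonal part of $Q_k(I+G)$. For large $k$ the contraction principle gives a solution with $\|G\|\le\frac12$. The substitution $Z=(I+G)W$ then yields $\hbar_k\partial_xW=(A+\Delta)W$. Here $A$ is scalar on each block and $\|\Delta\|=O(\delta_k)$. So on the rhombus the original system has a fundamental solution
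\[
\Phi_k(x)\exp\Bigl(\frac1{\hbar_k}\int_{x_0}^xA\,dx\Bigr),\qquad
\hbar_k\log\|\Phi_k(x)^{\pm1}\|\to0 .
\]
The class of $\Phi_k(x)$ is an isometry of the maximum norm on $\K^n$. This gives a chart with $\ell_i=\re\int_{x_0}^x\alpha_i$.
\end{proof}

\begin{lemma}\label{maxp}
Let $f:\tilde X\to\R$ be locally a maximum of finitely many functions, each a sum of at most $2n$ terms $\pm\ell$ with $\ell$ admissible. If $f\circ\gamma-f$ is constant for every $\gamma\in\Gamma$, then $f$ is harmonic. If $f$ is $\Gamma$-invariant, then $f$ is constant.
\end{lemma}

\begin{proof}
The form $df$ and the positive measure $dd^cf$ descend to $X'$, and $df$ satisfies the bound \eqref{rootbound}. Let $\eta_\delta$ be a cutoff function that vanishes within distance $\delta$ of $X\setminus X'$, equals $1$ beyond distance $2\delta$, and has gradient $O(1/\delta)$. Then
\[
\int\eta_\delta\,dd^cf=-\int d\eta_\delta\wedge d^cf=O(\delta^{1/n}),
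\]
so $dd^cf=0$. An invariant $f$ is bounded by \eqref{rootbound}, so it extends harmonically to the compact surface $X$.
\end{proof}

We shall repeatedly use the following consequence of the maximum principle. If a maximum of finitely many harmonic functions on a disc is harmonic, then a term that attains the maximum at one point attains it everywhere.

\begin{lemma}\label{unique}
Two flat families on the same representation have the same slopes, counted with multiplicity.
\end{lemma}

\begin{proof}
Take charts for $N$ and $N'$ on a disc, related by a matrix $g$ as in \eqref{compare}. For each $r$ the function
\[
f_r=\max_{|I|=|J|=r}\bigl(\ell'_I-\ell_J+\log|\det g_{IJ}|\bigr)
\]
is the supremum of the difference of the induced norms on $\bigwedge^rV$. It is therefore defined on all of $\tilde X$ and invariant. By Lemma \ref{maxp} it is constant.

Fix a point $x_0$ of the disc. Choose $(i_1,j_1)$ attaining $f_1(x_0)$, and use this entry as a pivot to clear its row and its column. By \eqref{compare} these operations change neither $N_{x_0}$ nor $N'_{x_0}$. Continue in the same way with the remaining rows and columns, with pivots $(i_2,j_2),(i_3,j_3),\dots$. We end with a monomial matrix, and the minors with $I_r=\{i_1,\dots,i_r\}$ and $J_r=\{j_1,\dots,j_r\}$ have not changed. Hence the term $(I_r,J_r)$ of $f_r$ attains the maximum at $x_0$, and so it is constant. Thus $d\ell'_{I_r}=d\ell_{J_r}$ for all $r$, which gives $d\ell'_{i_r}=d\ell_{j_r}$.
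\end{proof}

\begin{lemma}\label{select}
Suppose that an equivariant family of norms on $V$ is given on small discs by expressions $\max_a(\ell_a+\log|\phi_a|)$, where the $\ell_a$ are admissible and the finitely many forms $\phi_a$ span $V^*$. Then on each such disc there is a subset $I$ of the indices such that $(\phi_i)_{i\in I}$ is a basis and, for every $a$,
\begin{equation}\label{cramer}
\phi_a=\sum_{i\in I}g_{ai}\phi_i,\qquad \ell_a-\ell_i+\log|g_{ai}|\le0 .
\end{equation}
In particular the family is flat, with chart $(\ell_i,\phi_i)_{i\in I}$.
\end{lemma}

\begin{proof}
Let $r=\dim V$, fix a nonzero $w\in\bigwedge^rV$, and put $f=\max_{|I|=r}(\ell_I+\log|\phi_I(w)|)$. If $I$ attains the maximum at $x$, Cramer's rule gives \eqref{cramer} at $x$. The indices outside $I$ can then be omitted from $N_x$, so $f(x)$ is the induced norm of $w$. It follows that $f$ is defined on all of $\tilde X$ and that $f\circ\gamma-f=-\log|\det\gamma|$. By Lemma \ref{maxp} $f$ is harmonic, so a single $I$ attains the maximum on the whole disc.
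\end{proof}

\subsection{Periods and transcendence degree}

\begin{theorem}\label{periods}
Let $q$ be a nonzero point of $\Sigma\cap\cH_0$.
\begin{enumerate}
\item If $(t_k,\hbar_k)$ tends to $q$, then $\limsup\hbar_k\log|\chi_\gamma(t_k)|>0$ for some $\gamma$.
\item The real periods of $q$ span a $\Q$-vector space of dimension at most $\tau_F$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $V=\K^n$ and $\rho$ be as in Lemma \ref{wkb}. We first reduce to the case where $\rho$ is semisimple. Let $V_1\subset V$ be a subrepresentation, and apply Lemma \ref{select} to the restrictions to $V_1$ of the charts of $V$. The restricted family is flat, with slopes $d\ell_i$ for $i\in I$. By \eqref{compare} and \eqref{cramer}, we may replace $\phi_a$ by $\phi_a-\sum_{i\in I}g_{ai}\phi_i$ for each $a\notin I$ without changing the norms on $V$. The new forms vanish on $V_1$, and they give a chart for the quotient norms with slopes $d\ell_a$, $a\notin I$. So $V_1\oplus V/V_1$ carries a flat family with the same slopes as $V$. Repeating this, we may assume that $\rho$ is semisimple.

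(1) Suppose that $|\tr\rho(\gamma)|\le1$ for all $\gamma$. The trace form is nondegenerate on the semisimple algebra spanned by $\rho(\Gamma)$, so $\rho(\Gamma)$ is bounded. The supremum of the translates of any norm is then an invariant norm. It is a constant flat family, with slopes zero. Lemma \ref{unique} gives $q=0$, a contradiction.

(2) Write $q=\zeta\cdot q(t_0)$. Take a Zariski dense holomorphic arc through $t_0$, for instance $z\mapsto(z,\exp z-1,\exp z^2-1,\dots)$ in algebraic local coordinates. The function $\lambda$ is nonconstant on the arc, hence open, so there is a sequence on the arc that tends to $q$. Along the arc a nonzero rational function behaves like a power of $|\lambda|$. Evaluation along the sequence is therefore a ring homomorphism $F[\chi_\gamma:\gamma]\to\K$ under which the elements of $F^*$ have absolute value $1$.

Let $K_0$ be the fraction field of the image, and let $\Lambda\subset\R$ be the $\Q$-span of $\log|K_0^*|$. Elements whose values are linearly independent over $\Q$ are algebraically independent over $F$. Hence $\dim_\Q\Lambda\le\tau_F$, and it suffices to show that the real periods lie in $\Lambda$.

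Let $K$ be maximal among the subfields of $\K$ that contain $K_0$ and satisfy $\log|K^*|\subset\Lambda$. Since $\Lambda$ is divisible, $K$ is algebraically closed. For $z\in\K\setminus K$, maximality then gives an $a\in K$ with $\log|z-a|\notin\Lambda$. For all $a'\in K$ we get $|z-a'|=\max(|z-a|,|a-a'|)$. So a ball with center in $K$ that contains $z$ also contains $a$. As $\K$ is spherically complete, so is $K$.

Since $\rho$ is semisimple with traces in $K$, we have $V=V_K\otimes_K\K$ for a $\Gamma$-stable $K$-form $V_K$. In a chart of $V$, each $\log|\phi_i|$ induces a norm on a quotient of $V_K$, and this norm has the form \eqref{split} over $K$. By Lemma \ref{select}, the restriction of the family to $V_K$ is therefore flat over $K$. Extending scalars in its charts gives a second flat family on $V$. By Lemma \ref{unique}, the slopes on $V_K$ are again $\re\alpha_1,\dots,\re\alpha_n$.

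Let $(\ell_i,\phi_i)$ and $(\ell_j',\phi_j')$ be two charts of $V_K$ at a point, and let $(v_i)$ be the basis dual to $(\phi_i)$. Then
\[
\ell_i(x)=N_x(v_i)=\max_j\bigl(\ell'_j(x)+\log|\phi_j'(v_i)|\bigr),
\]
so $\ell_i$ differs from some $\ell_j'$ by a constant in $\Lambda$. The finite set of germs $\{\ell_i\}$ modulo $\Lambda$ is thus independent of the chart. By equivariance it descends to $X'$, where it is permuted by analytic continuation along loops. Take a loop along which a root $\alpha_i$ returns to itself, with real period $\varpi$, and take $\ell_i$ with $d\ell_i=\re\alpha_i$. Each turn adds $\varpi$ to $\ell_i$. So a positive multiple of $\varpi$ lies in $\Lambda$, and hence so does $\varpi$. These loops generate $H_1(X_q,\Z)$.
\end{proof}

To use part (2), we need to know that real periods are local coordinates on the spectral cone.

\begin{lemma}\label{immersion}
Let $\Sigma_0\subset\cH_0$ be an irreducible subvariety and $\Delta\subset\Sigma_0$ a small ball around a general point. The surfaces $X_q$, $q\in\Delta$, form a topologically trivial family, and $q\mapsto[\re\alpha]\in H^1(X_q,\R)$ is a real analytic immersion of $\Delta$. Its differential is $\dot q\mapsto[\re\dot\alpha]$, where $\dot\alpha$ is a holomorphic form on $X_q$ that depends $\C$-linearly on $\dot q$.
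\end{lemma}

\begin{proof}
Near a general point, the number of distinct roots is constant, and the points of $X\setminus S$ at which two of them meet are given by holomorphic functions $b(q)$ with disjoint graphs. The roots form a covering of the complement, in $(X\setminus S)\times\Delta$, of these graphs. This gives the topological triviality. Let $\dot\alpha$ be the derivative of $\alpha$ in the direction $\dot q$, with the point of $X$ held fixed. Its periods are the derivatives of the periods of $\alpha$.

We check that $\dot\alpha$ is holomorphic, writing $x$ for a local coordinate on $X$. At a point over $b(q)$ with ramification index $r$, we have $x=b(q)+z^r$ and $\alpha=y(z,q)\,dx$, where $y$ is bounded and hence holomorphic. Then
\[
\dot\alpha=\bigl(rz^{r-1}\dot y-\dot b\,\partial_zy\bigr)\,dz .
\]
Over a point of $S$ we have $x=z^r$ and $\alpha=y(z,q)\,dz$, with $y$ holomorphic by \eqref{rootbound}, and $\dot\alpha=\dot y\,dz$.

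A holomorphic form with purely imaginary periods is zero. So $[\re\dot\alpha]=0$ implies that all the roots are stationary, and then $\dot q=0$.
\end{proof}

\begin{cor}\label{lower}
If the exponents are constant, then $2\nu\le\tau_F$.
\end{cor}

\begin{proof}
By Lemma \ref{spectral} we have $\Sigma\subset\cH_0$. Apply Lemma \ref{immersion} to a component of dimension $\nu$. By Theorem \ref{periods}, each class $[\re\alpha]$ lies in a rational subspace of dimension at most $\tau_F$. There are countably many such subspaces. By Baire's theorem and analyticity, one of them contains the whole image of $\Delta$, which has real dimension $2\nu$.
\end{proof}

\section{A volume estimate on the parameter space}

Let $\theta$ be the Fubini-Study form of a projective embedding of $P$, normalized so that its powers compute degrees. The following is a variant of the Chern-Levine-Nirenberg inequalities \cite{CLN}. The main point of the proof is that the spectral curves along $D$ extend to a map $U\to\C^\nu$ which is almost holomorphic at large scale.

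\begin{prop}\label{volume}
Let $u$ be a smooth plurisubharmonic function on $U$ with $0\le u\le CR$. For $0\le j\le m$ and $r\ge1$,
\[
\int_{R\le r}(dd^cu)^j\wedge\theta^{m-j}=O(r^{2\nu-j}).
\]
\end{prop}

\begin{proof}
If $D=0$ then $u$ is constant, so assume $D\ne0$. All constants below are independent of $r$.

Put $l=n!$. We saw that $\cO_D(lD)$ is generated by sections that map $D$ onto a set of dimension $\nu-1$. Hence $\nu$ general linear combinations of them form a nowhere vanishing section of $\cO_D(lD)^{\oplus\nu}$. Lift it locally to holomorphic sections of $\cO(lD)^{\oplus\nu}$, and glue the lifts by a smooth partition of unity on $P$. We obtain a smooth map $h:U\to\C^\nu$. Locally $h=\lambda^{-l}G$, where $G$ is smooth and has no zero on $D$. Two lifts differ by a section of $\cO((l-1)D)^{\oplus\nu}$. After multiplying $h$ by a constant, we therefore have
\[
|h|\le\tfrac12R^l,\qquad R^l\le C(1+|h|),\qquad|\bar\partial h|_\theta\le CR^{l-1}.
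\]
Let $g=h/r^l$ and $U_r=\{|g|\le1\}$. The set $U_r$ is compact, and on it $R\le Cr$ and $|\bar\partial g|_\theta\le C/r$. For a constant $A>0$ define
\[
\beta=i\sum_{a=1}^\nu dg_a\wedge d\bar g_a,\qquad
\sigma=\beta+\frac A{r^2}\theta,\qquad
\kappa=i\sum_{a=1}^\nu\partial g_a\wedge\overline{\partial g_a}+\frac A{r^2}\theta .
\]
The form $\sigma$ is closed, and $\kappa$ is a Hermitian metric. We measure forms with $\kappa$. On $U_r$ we have $|\partial g|\le C$ and $|\bar\partial g|\le CA^{-1/2}$, so $|\sigma-\kappa|\le CA^{-1/2}$, with $C$ independent of $A\ge1$. The coefficients of a positive form are dominated by its trace. We can thus fix $A$ so large that, for every product $\Psi$ of $j$ semipositive $(1,1)$-forms, the three forms
\begin{equation}\label{tame}
\Psi\wedge\sigma^{m-j},\qquad\Psi\wedge\kappa^{m-j},\qquad|\Psi|\,\kappa^m
\end{equation}
are nonnegative and comparable on $U_r$.

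Let $v=\exp(u/r)$. It is bounded on $U_r$, where it satisfies
\[
r^{-1}dd^cu\le dd^cv,\qquad dv\wedge d^cv\le C\,dd^cv .
\]
Take a unitary coframe in which $dd^cv$ is diagonal, with eigenvalues $a_i\ge0$. The components of $\partial v$ satisfy $|v_i|^2\le Ca_i$. Up to constants and conjugation, the coefficients of $d^cv\wedge(dd^cv)^{j-1}$ are the products $v_i\prod_{k\in I}a_k$ with $|I|=j-1$ and $i\notin I$. Hence
\begin{equation}\label{cs}
|d^cv\wedge(dd^cv)^{j-1}|^2\le C\,|(dd^cv)^{j-1}|\,|(dd^cv)^j| .
\end{equation}

Let $\eta=\eta_0\circ g$, where $\eta_0:\C^\nu\to[0,1]$ is smooth, has compact support in the unit ball and equals $1$ on the ball of radius $\frac12$. Then $|d\eta|\le C$, and $\eta=1$ where $R\le r$. Put
\[
I_j=\int\eta^{2j+2}(dd^cv)^j\wedge\sigma^{m-j}.
\]
For $j\ge1$, Stokes' theorem followed by \eqref{tame}, \eqref{cs} and the Cauchy-Schwarz inequality gives
\[
I_j=-(2j+2)\int\eta^{2j+1}d\eta\wedge d^cv\wedge(dd^cv)^{j-1}\wedge\sigma^{m-j}\le C\,(I_{j-1}I_j)^{1/2}.
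\]
So $I_j\le CI_0$ for all $j$. Since $\kappa\ge Ar^{-2}\theta$, we conclude that
\begin{equation}\label{almost}
r^{-j-2(m-j)}\int_{R\le r}(dd^cu)^j\wedge\theta^{m-j}\le CI_0 .
\end{equation}

It remains to bound $I_0$. Since $\beta$ is pulled back from $\C^\nu$, we have $\beta^{\nu+1}=0$, and so
\[
I_0=\sum_{k\le\nu}\binom mk\Bigl(\frac A{r^2}\Bigr)^{m-k}\int\eta^2\beta^k\wedge\theta^{m-k}.
\]
The integrals on the right are bounded. Indeed, on each of finitely many relatively compact charts $g=z^lG$, where $z=1/(r\lambda)$ is bounded on $U_r$. So there $\beta$ and $\theta$ are bounded for the metric $\theta+z^*\theta_1$, where $\theta_1$ is the Fubini-Study form of $\PP^1$. The volume of this metric is a constant times $\int\theta^m+m\int z^*\theta_1\wedge\theta^{m-1}$. The last integral is at most the degree of a general level set of the rational function $\lambda$, which does not depend on $r$.

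Thus $I_0=O(r^{2\nu-2m})$, and \eqref{almost} gives the result.
\end{proof}

\section{An algebraic parameterized Riemann-Hilbert Problem}

We can now solve the following problem.

\begin{quotation}\noindent\emph{Given an algebraic family of regular singular systems with fixed singular points, decide from the equations whether their monodromy representations also form an algebraic family.}\end{quotation}

Finitely many traces generate the algebra of all traces \cite{Pr}. Let $\chi:U\to\C^N$ have as coordinates these traces together with the functions $\exp(\pm2\pi i\eps_k)$. The latter are eigenvalues of monodromy matrices, so including them does not change $\mu$, $\tau$ or $\tau_F$. Put $u=\log(1+|\chi|^2)$. By Lemmas \ref{upper} and \ref{spectral} we have $u\le CR$.

\begin{lemma}\label{proper}
There is a constant $C$ such that $R\le C(1+u+|\eps|)$ on $U$. The image $\tilde W$ of $(\chi,\eps):U\to\C^N\times\C^{ns}$ is a closed irreducible analytic set of dimension $\mu$. The contiguities form a group $\cC$, namely the stabilizer of $\tilde W$ in $\Z^{ns}$ acting by translation on the second factor.
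\end{lemma}

\begin{proof}
If the inequality fails, there is a sequence $t_k\to t_0\in D$ along which $(1+u+|\eps|)/R\to0$. After passing to a subsequence, $(t_k,|\lambda(t_k)|)$ tends to some $q\ne0$. Since $\lambda\eps$ vanishes at $t_0$, Lemma \ref{spectral} gives $q\in\cH_0$. Every trace is a polynomial in $\chi$, so this contradicts Theorem \ref{periods}(1). Hence $(\chi,\eps)$ is proper, and Remmert's theorem gives the assertion on $\tilde W$.

The image of $T$ lies in $\tilde W$, and the image of any dense Zariski open subset of $T$ contains a dense open subset of $\tilde W$. So a contiguity maps $\tilde W$ into itself, and hence onto itself. Conversely, suppose that $k$ stabilizes $\tilde W$. Then the set of $t$ for which there is a $t'\sim t$ with $\eps(t')=\eps(t)+k$ has nonempty interior. This set is a countable union of constructible sets. Indeed, $t'\sim t$ means that gauge transformations of some degree make the two systems block triangular with equal diagonal blocks. By Baire's theorem one of these constructible sets is Zariski dense, so $k$ is a contiguity.
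\end{proof}

We shall use two classical theorems. The first, due to Bishop and Stoll \cite{Bi,St}, says that a closed analytic subset of $\C^N$ of pure dimension and finite Fubini-Study volume is algebraic. The second is Ax's theorem \cite{Ax}: if holomorphic functions $f_1,\dots,f_k$ on a connected manifold are linearly independent over $\Q$ modulo constants, then the $f_i$ and $\exp f_i$ have transcendence degree at least $k$ plus the generic rank of $(f_1,\dots,f_k)$.

\begin{theorem}\label{main}
Every family satisfies
\[
\mu\le2\nu-e\le\tau_F\le\tau .
\]
It is bialgebraic if and only if $\mu=2\nu-e$ and its group of contiguities has rank $e$. In particular, a family with constant exponents is bialgebraic if and only if $\mu=2\nu$.
\end{theorem}

\begin{proof}
\emph{The inequalities.} The last one is clear. Suppose first that $e=0$. Corollary \ref{lower} gives $2\nu\le\tau_F$. The integral in Proposition \ref{volume} with $j=\mu$ is nondecreasing in $r$ and positive for large $r$, so $\mu\le2\nu$.

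In general, choose $t\in U$ outside a suitable set of measure zero. Let $P'$ be the component through $t$ of the fibre of $\eps$, and mark the invariants of the subfamily over $P'$ with primes. We have $\mu'=\mu-e$ because $\ker d\chi\subset\ker d\eps$, and $\nu'=\nu-e$ by Proposition \ref{nu}. The Zariski closure $Z$ of the graph of $\chi$ has dimension $m+\tau_F$. Its projection to the coordinates $(\eps,\exp2\pi i\eps)$ has an image of dimension at least $2e$, since $e$ independent variables and their exponentials are algebraically independent. So the fibre of this projection has dimension at most $m+\tau_F-2e$ at $(t,\chi(t))$. It contains the Zariski closure of the graph over $P'\cap U$, which is irreducible of dimension $m-e+\tau_F'$. Therefore
\[
\mu-e=\mu'\le2\nu'=2\nu-2e\le\tau'_F\le\tau_F-e .
\]

\emph{Sufficiency.} Suppose that $\mu=2\nu-e$ and that $\cC$ has rank $e$. The Zariski closure $\mathcal E$ of $\eps(T)$ is stable under $\cC$, hence under its complex span. So $\mathcal E$ is a translate of that span. A bound on $\chi$ bounds the imaginary part of $\eps$, and so bounds $\eps$ modulo $\cC$. The map $\tilde W/\cC\to\C^N$ is therefore proper, and $W=\chi(U)$ is a closed irreducible analytic set of dimension $\mu$.

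Let $\theta_N=dd^c\log(1+|w|^2)$ on $\C^N$ and let $Q\subset W$ be compact. Each $w\in Q$ has a lift $(w,\eps_w)\in\tilde W$ with $\eps_w$ bounded in terms of $Q$. For $k\in\cC$, the fibres of $(\chi,\eps)$ over the points $(w,\eps_w+k)$ are disjoint, nonempty and compact. For almost all $w$ they have dimension $m-\mu$, and the integral of $\theta^{m-\mu}$ over each of them is at least $1$. By Lemma \ref{proper} we have $R\le C_Q+C|k|$ on the $k$th fibre, with $C$ independent of $Q$. So for large $r$ at least $cr^e$ of these fibres lie in $\{R\le r\}$, where $c>0$ is independent of $Q$. Fubini's theorem and Proposition \ref{volume} now give
\[
c\,r^e\int_Q\theta_N^\mu\ \le\ \int_{R\le r}(dd^cu)^\mu\wedge\theta^{m-\mu}\ \le\ C'r^{2\nu-\mu}=C'r^e .
\]
Thus $W$ has finite Fubini-Study volume. It is algebraic by the theorem of Bishop and Stoll, and so $\tau=\mu$.

\emph{Necessity.} Suppose that $\tau=\mu$. The inequalities give $\mu=2\nu-e$. Let $W$ be the Zariski closure of $\chi(U)$, and let $W_1\subset(\C^*)^{ns}$ be the Zariski closure of its projection to the coordinates $\exp2\pi i\eps$. As $\chi(U)$ contains an open subset of $W$, we have $\dim W_1=e$. So $\eps$ and $\exp2\pi i\eps$ have transcendence degree at most $2e$. By Ax's theorem, $\mathcal E$ is a translate of a rational subspace. Hence $W_1$ is a coset of a torus, and $\mathcal E\to W_1$ is its universal cover, with a group $\cC_0\subset\Z^{ns}$ of rank $e$.

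A dominant morphism of smooth irreducible varieties maps the fundamental group onto a subgroup of finite index. Applying this to the smooth locus of $W$, we see that $W\times_{W_1}\mathcal E$ has finitely many irreducible analytic components. They have dimension $\mu$, so $\tilde W$ is one of them. Its stabilizer $\cC$ therefore has finite index in $\cC_0$.
\end{proof}

For $S=\emptyset$ the theorem applies to Simpson's moduli spaces \cite{Si94}. An irreducible closed subvariety of the de Rham moduli space is dominated by a family, and its dimension is $\mu$. Its image in the character variety is algebraic exactly when that family is bialgebraic, hence exactly when its dimension is $2\nu$.

An automorphism of the field $\C$ can be applied to the coefficients of $X$, $S$, $T$ and $(E,\nabla)$. It is in general discontinuous, so the monodromy of the resulting \emph{conjugate} family has no evident relation to the original one.

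\begin{cor}\label{absolute}
Every conjugate of a bialgebraic family is bialgebraic. A bialgebraic family satisfies $\mu\equiv e\pmod2$.
\end{cor}

\begin{proof}
The numbers $e$ and $\nu$, the relation $\sim$ and the contiguities are defined algebraically. The fibres of $(\chi,\eps)$ on $U$ are compact, hence algebraic. On a dense Zariski open set they are described by $\sim$ and $\eps$, and their smallest local dimension is $m-\mu$. So $\mu$ is also invariant, and Theorem \ref{main} gives both assertions.
\end{proof}

In particular, take an algebraic family of representations with constant local eigenvalues and an odd number of moduli. The analytic family of systems that realizes it by \cite[Theorem 5.1]{MS} can never be made algebraic, even after an analytic change of parameters. The next corollary extends to all ranks the abelian varieties that occur in Simpson's rank one theorem.

\begin{cor}
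Consider a bialgebraic family with constant exponents, and let $q$ be a general point of a component of $\Sigma$ of dimension $\nu$. The forms $\dot\alpha$, for $\dot q$ tangent to $\Sigma$ at $q$, are exactly the holomorphic $1$-forms that come from a quotient of dimension $\mu/2$ of the Jacobian of $X_q$.
\end{cor}

\begin{proof}
Here $\tau_F=2\nu$. By the proof of Corollary \ref{lower}, the classes $[\re\dot\alpha]$ fill a rational subspace of $H^1(X_q,\R)$ of dimension $2\nu$. The $\dot\alpha$ form a complex space of holomorphic forms, so this subspace is a Hodge substructure.
\end{proof}

Scalar equations without apparent singularities lie at the other extreme.

\begin{cor}\label{dense}
Let $n\ge2$.
\begin{enumerate}
\item On $\PP^1$, fix $s\ge3$ points and exponents that satisfy the Fuchs relation. Consider the Fuchsian equations of order $n$ with these exponents and no other singularities. Their monodromy representations are Zariski dense in an irreducible component, of maximal dimension $(n-1)(n(s-2)-2)$, of the character variety with the corresponding local eigenvalues.
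\item On a compact Riemann surface of genus $g\ge2$, the monodromy representations of the $\mathrm{SL}_n$-opers are Zariski dense in the $\mathrm{SL}_n$-character variety.
\end{enumerate}
\end{cor}

\begin{proof}
(1) These equations form an affine space of dimension $a=\dim\cH_0=\frac12(n-1)(n(s-2)-2)$. By Example \ref{noapp} we have $\nu=a$, so $\tau\ge2a$. On the other hand, every representation with the given eigenvalues is the monodromy of a logarithmic connection on some $\bigoplus\cO(k_i)$ \cite{De}. These connections form countably many families with constant exponents, and each family has $\mu\le2\nu\le2\dim\cH_0$. So the character variety has dimension at most $2a$.

(2) For a fixed theta characteristic, the opers form an affine space of dimension $(n^2-1)(g-1)$. In a rational trivialization they are scalar equations with fixed poles, so $\tau\ge2(n^2-1)(g-1)$ by Example \ref{noapp}. The character variety is irreducible of this dimension \cite{RBC}.
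\end{proof}

For $n=2$, part (2) is the theorem of Dumas and Kent \cite{DK}.

Our results also apply to integrable logarithmic connections on a smooth projective variety of any dimension. Restriction to a general complete intersection curve is surjective on fundamental groups, so it does not change the functions $\chi_\gamma$. Theorem \ref{main} on that curve then decides bialgebraicity, and Corollary \ref{absolute} holds as stated.

Theorem \ref{main} is a criterion and not a list: we do not show that all bialgebraic families arise from geometric constructions. Nor does it address the arithmetic conjectures of \cite{Si90,BW}, which concern fields of definition and are already substantial for a single equation.

\end{document}
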